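\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\Ub}{\bar U}
\newcommand{\Ut}{\tilde U}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}
\newcommand{\I}{\mathcal I}
\newcommand{\Rs}{\mathcal R}
\newcommand{\rr}{\mathbf r}
\newcommand{\lb}{\mathbf l}
\newcommand{\kk}{\mathsf k}
\newcommand{\ee}{\mathsf e}

\begin{document}

\title[Two viscous shocks under large periodic perturbations]{Global stability of a composite wave of two viscous shocks under large periodic perturbations for 1-D full compressible Navier--Stokes equations}
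\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a composite wave of two weak viscous shocks of the 1-D full compressible Navier--Stokes equations is globally asymptotically stable. The perturbation consists of a periodic oscillation at each end of the line and an $H^1$ part. All three may be arbitrarily large, and the admissible shock strength does not depend on them. Every $\gamma>1$ and every ratio of the two strengths is allowed. If the $H^1$ part has finite mass, the shifts of the shocks converge to explicit constants. The proof combines a weighted nonlinear Poincar\'e inequality with shifts that keep the reference shocks ahead of the large part of the solution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In Lagrangian mass coordinates, a viscous and heat-conducting ideal gas on the line obeys the full compressible Navier--Stokes (N-S) equations
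\begin{equation}\label{NS}
\begin{cases}
v_t-u_x=0,\\
u_t+p_x=\mu(u_x/v)_x,\\
E_t+(pu)_x=\kappa(\theta_x/v)_x+\mu(uu_x/v)_x.
\end{cases}
\end{equation}
Here $v>0$, $u$ and $\theta>0$ are the specific volume, velocity and temperature, $p=R\theta/v$, $E=c_v\theta+u^2/2$ and $c_v=R/(\gamma-1)$. The constants $R,\mu,\kappa>0$ and $\gamma>1$ are arbitrary. With $U=(v,u,E)$ and $F(U)=(-u,p,pu)$, we write \eqref{NS} as
\[
U_t+F(U)_x=\V_x,\qquad \V=\V(U)=B(U)U_x .
\]
The matrix $A=F'$ has eigenvalues $\lambda_3=-\lambda_1=\sqrt{\gamma p/v}$ and $\lambda_2=0$. Let $\rr_i,\lb_i$ be dual bases of right and left eigenvectors.

Suppose that a 1-shock joins $\Ub_l$ to $\Ub_m$ and a 3-shock joins $\Ub_m$ to $\Ub_r$. Denoting the jumps from left to right by $[\cdot]_1$ and $[\cdot]_3$, this means
\begin{equation}\label{RH}
[F]_i=s_i[U]_i,\qquad \lambda_1(\Ub_m)<s_1<\lambda_1(\Ub_l),\qquad \lambda_3(\Ub_r)<s_3<\lambda_3(\Ub_m).
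\end{equation}
The corresponding viscous shocks are the travelling waves $S_i(x-s_it)$ of \eqref{NS} with these end states. We study the Cauchy problem with data $U_0$ such that
\begin{equation}\label{ic}
U_0\in H^1_{\rm loc}(\R),\quad \inf v_0,\ \inf\theta_0>0,\quad U_0-U_{0l}\in H^1(-\infty,0),\quad U_0-U_{0r}\in H^1(0,\infty),
\end{equation}
where $U_{0l},U_{0r}\in H^1_{\rm loc}$ are periodic, with periods $\pi_l,\pi_r$ and averages $\Ub_l,\Ub_r$.

The stability of one viscous shock under small localized perturbations was first proved for systems under a zero-mass condition \cite{MN,KM,Go}, which was later removed \cite{Liu,SX,LZ}. Huang--Matsumura \cite{HM} treated two weak shocks of comparable strengths for \eqref{NS}. The method of $a$-contraction with shifts of Kang--Vasseur \cite{KV} has since led to results for generic Riemann solutions \cite{KVW}, for two shocks of unrelated strengths \cite{HKK,HL}, and for general viscous systems \cite{KMV}. In particular, Huang--Lee \cite{HL} handle two shocks and a contact wave for \eqref{NS}. Their perturbation is small in $H^1$, and their shifts are shown to be $o(t)$.

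Less is known for large perturbations. Contraction estimates without a size restriction hold for the barotropic equations with certain degenerate viscosities \cite{KV} and for Brenner's model \cite{EEK}. Both use a diffusion in the equation for $v$. For constant viscosity, Zhang--Zhao \cite{ZZ} recently proved the stability of one shock of the isentropic equations under large $H^1$ perturbations, and announced an extension to the full system. Their shock must be weak in terms of the size of the perturbation, so a fixed shock is not shown to attract all data. The threshold of Li--Liu \cite{LL} for contact waves also depends on the data.

Periodic perturbations of shocks were studied for scalar laws in \cite{XYY} and for the isentropic N-S equations in \cite{HY}; see \cite{LWX} for contact and rarefaction waves. The work closest to ours is that of Q.~Yuan and Y.~Yuan \cite{YY}. They proved that the solution of \eqref{NS}, \eqref{ic} tends to the composite wave with constant shifts. They assume that $1<\gamma\le2$, that the strengths are small and comparable, that the periodic perturbations are smaller in $H^3$ than each component of $\Ub_r-\Ub_l$, and that the localized perturbation is small in $L^1$ and has a small anti-derivative in $H^2$.

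In this paper we remove all these smallness conditions on the data, together with the restrictions on $\gamma$ and on the ratio of the strengths. The shocks must be weak, but only in terms of the gas and of $\Ub_m$; see Theorem~\ref{Thm}. To our knowledge, this is new even without periodic perturbations.

We work in the framework of \cite{KV}. The difficulty is that the relative entropy does not control its flux where the solution is large. We therefore start the reference shocks far out, where the solution is small, and add to their speeds a multiple of the entropy dissipation. A large wave then cannot reach them from behind. To keep the solution small in front of them, they must also stay supersonic. This constraint leads to a weight of large variation and to the inequality in Lemma~\ref{Lem-P}. Finally, a maximum principle for the anti-derivatives identifies the limits of the shifts.

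Section~2 contains the preliminary lemmas, the ansatz and the main result. Section~3 reformulates the problem in terms of the relative entropy, and Section~4 proves the a priori estimates. The large time behavior is obtained in Section~5. The preliminary lemmas are proved in Section~6 and the appendix.

\section{Ansatz and Main Results}

\subsection{Preliminaries}
\textbf{Notations.} We write $\|\cdot\|$ for the norm of $L^2(\R)$ and $\langle\cdot\rangle$ for the average over a period. A constant is \emph{absolute} if it depends only on $R,\gamma,\mu,\kappa$ and $\Ub_m$. Fix a smooth nondecreasing $\chi_0$ with $\chi_0=0$ for $x\le0$ and $\chi_0=1$ for $x\ge1$. The strengths
\[
\delta_1=s_1-\lambda_1(\Ub_m),\qquad \delta_3=\lambda_3(\Ub_m)-s_3
\]
of weak shocks are comparable to $|[U]_1|$ and $|[U]_3|$. For a function $f$ of the state, let $f(U|\Ut)=f(U)-f(\Ut)-f'(\Ut)(U-\Ut)$.

The entropy is $\mathfrak s=R\ln v+c_v\ln\theta$, and the relative entropy is
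\[
\eta(U|\Ut)=-\mathfrak s(U|\Ut)=R\Big(\frac v{\tilde v}-1-\ln\frac v{\tilde v}\Big)+c_v\Big(\frac\theta{\tilde\theta}-1-\ln\frac\theta{\tilde\theta}\Big)+\frac{(u-\tilde u)^2}{2\tilde\theta}.
\]
Put $Z=-\nabla\mathfrak s=(-R/v,z)$, where $z=(u/\theta,-1/\theta)$ depends only on $(u,E)$. Then $Z'$ is positive definite, $Z^TA=0$, and $Z'A$ is symmetric. Moreover $\V=(0,K(U)z_x)$, where
\[
K(U)=\frac\theta v\begin{pmatrix}\mu&\mu u\\ \mu u&\mu u^2+\kappa\theta\end{pmatrix}>0,\qquad
\D:=z_x\cdot Kz_x=\frac{\mu u_x^2}{v\theta}+\frac{\kappa\theta_x^2}{v\theta^2}.
\]
The function $\eta_m=\eta(U|\Ub_m)$ satisfies
\begin{equation}\label{ent}
\p_t\eta_m+\p_xJ_m=-\D,\qquad J_m=(p-\bar p_m)(u-\bar u_m)/\bar\theta_m-(z-\bar z_m)\cdot Kz_x .
\end{equation}

The reflection $(x,u)\mapsto(-x,-u)$ exchanges the two shocks. We therefore describe the 3-shock, and abbreviate $s=s_3$, $\delta=\delta_3$, $S=S_3$. Normalize $\rr=\rr_3(\Ub_m)$ by $\nabla\lambda_3\cdot\rr=1$, and set
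\[
n=\rr\cdot Z'(\Ub_m)\rr,\qquad \mathbf z=z'(\Ub_m)\rr\ne0,\qquad K_m=K(\Ub_m),\qquad \nu=\mathbf z\cdot K_m\mathbf z/n>0 .
\]

\begin{Lem}[\cite{MP,Pe}]\label{Lem-shock}
For a weak shock the profile $S$ exists. After a translation, there is an increasing function $g:\R\to(0,1)$ with $g(0)=1/2$ such that
\begin{gather*}
\nu g'=\delta g(1-g)(1+O(\delta)),\qquad S'=-2\delta g'(\rr+O(\delta)),\\
|S''|\le C\delta^2g',\qquad \lambda_3(S)-s=\delta(1-2g)+O(\delta^2).
\end{gather*}
\end{Lem}

Indeed, on the center manifold of the profile equation, $y=\lb_3(\Ub_m)(S-\Ub_m)$ solves $\nu y'=y(y-y_r)(\frac12+O(\delta))$ with $y_r=-2\delta+O(\delta^2)$, and one takes $g=y/y_r$.

\begin{Lem}\label{Lem-per}
For $k=l,r$, the datum $U_{0k}$ generates a global periodic solution $U_k=\Ub_k+\Pi_k$ with $v_k,\theta_k$ bounded away from zero and $\langle\Pi_k\rangle=0$. Set
\[
\varpi_0=\sum_k\|\Pi_k\|_{H^1(0,\pi_k)},\qquad \varpi_1=\varpi_0+\sum_k\|\p_x^2(u_k,\theta_k)\|_{L^2(0,\pi_k)},\qquad \varpi=\varpi_1+\varpi_1^2 .
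\]
Then $e^{\alpha t}\varpi_0\in L^\infty(0,\infty)$ and $e^{\alpha t}\varpi_1\in L^2(0,\infty)$ for some $\alpha>0$.
\end{Lem}

Let $U^\flat=(1-\chi_0)U_l+\chi_0U_r$ and $\Pi=(1-\chi_0)\Pi_l+\chi_0\Pi_r$. By a \emph{solution} on $[0,T]$ we mean one with $\inf v,\inf\theta>0$ and
\[
U-U^\flat\in C([0,T];H^1(\R)),\qquad (u-u^\flat,E-E^\flat)\in L^2(0,T;H^2(\R)).
\]

The next lemma localizes the estimates of Kazhikhov--Shelukhin \cite{KS} and Jiang \cite{Ji}; see also Li--Liang \cite{LiL}. It is local in $x$, so it also applies to periodic solutions.

\begin{Lem}\label{Lem-reg}
Let $I'\Subset I$ be bounded intervals. If a solution on $[0,T]$ satisfies
\[
\|(\ln v,u,\ln\theta)(0)\|_{H^1(I)}+\sup_{t\le T}\int_I\eta_m\,dx+\int_0^T\!\!\int_I\D\,dxdt\le M,
\]
then $\sup_{t\le T}\|(\ln v,u,\ln\theta)\|_{H^1(I')}\le C$. Apart from absolute constants, $C$ depends only on $M$, $|I|$ and $\operatorname{dist}(I',\p I)$. It does not depend on $T$.
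\end{Lem}

One particle with bounded dissipation shields a half-line for a short time, whatever happens on its other side.

\begin{Lem}\label{Lem-half}
For each $M\ge1$ there are $\tau(M),C(M)>0$ with the following property. Let $U$ be a solution on $[t_0,t_1]$ with $t_1-t_0\le\tau(M)$. Suppose that $v^{\pm1},\theta^{\pm1},|u|\le M$ for $x\ge x_0$ at time $t_0$, and that $\int_{t_0}^{t_1}\D(x_0,t)\,dt\le M$. Then, for every unit interval $I\subset[x_0,\infty)$,
\[
\sup_{[t_0,t_1]}\int_I\eta_m\,dx+\int_{t_0}^{t_1}\!\!\int_I\D\,dxdt+\int_{t_0}^{t_1}|J_m(x_0,t)|\,dt\le C(M).
\]
\end{Lem}

\begin{Lem}\label{Lem-exist}
The problem \eqref{NS}, \eqref{ic} has a unique global solution.
\end{Lem}

The last lemma is a weighted form of the nonlinear Poincar\'e inequality of \cite{KV}. There the weight is almost constant, whereas we need $\lambda$ close to $1$. For $\lambda\in[\frac45,1)$, $\rho=1-\lambda g$, and a bounded $f=f(g)\in H^1_{\rm loc}(0,1)$, define
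\begin{gather*}
\I(f)=\int_0^1g(1-g)f_g^2\,dg,\qquad \mathcal M(f)=\I(f)+\int_0^1(f^2+|f|^3)\,dg,\\
y(f)=\int_0^1(\lambda f^2+2f)\,dg,\qquad \mathcal B(f)=\int_0^1\rho\Big[f^2+\frac{2\lambda}3f^3-g(1-g)f_g^2\Big]dg .
\end{gather*}

\begin{Lem}\label{Lem-P}
There are $c_\lambda,C_\lambda>0$ such that, whenever $\I(f)<\infty$,
\[
\mathcal B(f)+c_\lambda\mathcal M(f)\le\Psi(y(f)),\qquad
\Psi(y):=\begin{cases}C_\lambda y^2,&y\ge0,\\ \min\{C_\lambda y^2,|y|/3\},&y\le0.\end{cases}
\]
\end{Lem}

\subsection{Ansatz}
We construct the ansatz on $x>0$; the one on $x<0$ is its mirror image. It involves absolute constants $\lambda,K_0,\e,\iota$, which are fixed in this order in Section~4. The strength $\delta$ is then taken small in terms of them. Put
\[
L=\delta^{-9/8},\qquad a=\frac1{1-\lambda g},\qquad \chi=\chi_0(\cdot/\iota),\qquad \Theta(y)=\max\{K_0y,-\tfrac34\}+y_+^2 .
\]

The size of the data enters only through two choices. First, choose $T_0$ so large that $\sup_{t\ge T_0}\varpi_0+\int_{T_0}^\infty\varpi$ is as small as we need in terms of $\delta_1$ and $\delta_3$. \emph{For the ansatz, and throughout Sections 3 and 4, we take $T_0$ as the origin of time.} Second, choose $X_0>L+2$ so large that
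\begin{equation}\label{X0}
\|(U-U_r)(0)\|_{H^1(X_0-L-1,\infty)}\le\delta .
\end{equation}

Given a position $X(t)$ and a length $\ell(t)\ge0$, we evaluate $S,g,a$ and their derivatives at $x-X(t)$. As in \cite{XYY,YY}, the ansatz carries the oscillation of the far field:
\begin{equation}\label{ansatz}
\Ut=S+\chi_0(x-X)\Pi_r,\qquad \phi=U-\Ut,\qquad \omega=z(U)-z(\Ut),\qquad \eta=\eta(U|\Ut).
\end{equation}
It is used only to the right of $b=X-L-\ell$. Define
\begin{align*}
Y&=\frac1{2n\delta^2}\int_b^\infty\big(a'\eta-aZ'(\Ut)\phi\cdot S'\big)dx,\\
\G&=\int_0^b\D\,dx+\int_b^\infty\big(|\omega_x|^2+\delta g'|\phi|^2\big)dx+\delta^3Y\Theta(Y)\ \ge0,
\end{align*}
and let $(X,\ell)$ solve
\begin{equation}\label{ode}
\dot X=s+\beta,\quad \beta=\delta\Theta(Y)+\delta^{-7/4}\G,\qquad \dot\ell=\delta-\ell^3\G,\qquad (X,\ell)(0)=(X_0,0).
\end{equation}
The right-hand sides are continuous in $(t,X,\ell)$. Along any solution $0\le\ell\le\delta t$ and
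\begin{equation}\label{speed}
\dot b\ge s-2\delta+\delta^{-7/4}\G,\qquad |\dot X|\le C(1+\delta^{-2}\G).
\end{equation}
On $[0,T]$ we also have $\G\le C_T(1+X)$. Hence Peano's theorem gives a global $C^1$ solution of \eqref{ode}, and we fix one.

\subsection{Main result}
In the original time variable, set
\[
\mathbf c_k=\Big\langle\int_0^x\Pi_k(y,0)\,dy\Big\rangle+\int_0^\infty\big\langle\V(U_k)-F(U_k)+F(\Ub_k)\big\rangle dt,\qquad k=l,r,
\]
and, when the integral converges at both ends,
\begin{equation}\label{C}
\mathcal C=\int_\R\big(U_0-S_1-S_3+\Ub_m-\Pi(\cdot,0)\big)(x)\,dx+\mathbf c_r-\mathbf c_l .
\end{equation}
For weak shocks $[U]_1,\rr_2(\Ub_m),[U]_3$ form a basis. Thus there are unique numbers $\xi_i$ with
\begin{equation}\label{xi}
\xi_1[U]_1+\xi_3[U]_3+\mathcal C=\xi_2\rr_2(\Ub_m).
\end{equation}

\begin{Thm}\label{Thm}
There is $\delta_0>0$, depending only on $R,\gamma,\mu,\kappa$ and $\Ub_m$, such that the following holds. Assume \eqref{RH} with $|[U]_1|,|[U]_3|\le\delta_0$, and let $U_0$ be any datum satisfying \eqref{ic}.
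\begin{enumerate}
\item[(i)] There is a unique global solution, and $v,\theta$ are bounded above and below by positive constants on $\R\times[0,\infty)$. There are $C^1$ curves $X_1,X_3$ with $\dot X_i\to s_i$ such that
\[
\big\|U(t)-S_1(\cdot-X_1(t))-S_3(\cdot-X_3(t))+\Ub_m-\Pi(t)\big\|_{H^1(\R)}\to0\quad\text{as }t\to\infty .
\]
\item[(ii)] If the improper integral in \eqref{C} converges at both ends, for instance if the integrand is in $L^1$, then $X_i(t)-s_it\to\xi_i$ for $i=1,3$. In particular,
\[
\sup_{x\in\R}\big|U(x,t)-S_1(x-s_1t-\xi_1)-S_3(x-s_3t-\xi_3)+\Ub_m\big|\to0 .
\]
\end{enumerate}
\end{Thm}

\begin{Rem}
Equation \eqref{xi} is the mass relation of \cite{YY}, with $(\xi_1,\xi_3)=(\xi,\xi+\sigma)$ in their notation. There is one difference. Viscosity contributes $-\mu\langle\ln(v_{0k}/\bar v_k)\rangle$ to the second component of $\mathbf c_k$, and this term has the opposite sign in the arXiv version of \cite{YY}.
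\end{Rem}

\begin{Rem}
The theorem covers symmetric collisions, where $\bar v_l=\bar v_r$ and the smallness condition of \cite{YY} cannot hold. It does not cover strong shocks or patterns containing a contact or rarefaction wave, and it gives no rate of convergence.
\end{Rem}

\section{Reformulation of the problem}

Let $\Ut$ be any reference state, with residual $\Rs=\Ut_t+F(\Ut)_x-\V(\Ut)_x$. Define $\phi,\omega,\eta$ as in \eqref{ansatz}, and let $q=-Z(\Ut)\cdot(F(U)-F(\Ut))$. Since $Z^TA=0$ and $Z'A$ is symmetric,
\begin{equation}\label{rel}
\eta_t+(q-\omega\cdot\mathcal W)_x=-\omega_x\cdot\mathcal W-Z(\Ut)_x\cdot F(U|\Ut)+Z(U|\Ut)\cdot\V(\Ut)_x-Z'(\Ut)\phi\cdot\Rs,
\end{equation}
where $\mathcal W=K(U)\omega_x+(K(U)-K(\Ut))z(\Ut)_x$. The first components of $F(U|\Ut)$ and $\V$ vanish. So the second term on the right is $O(|z(\Ut)_x||\phi|^2)$ and the third is $O(|\omega|^2|\V(\Ut)_x|)$.

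We split off the component of the perturbation in the direction of the shock:
\[
w=\frac{\mathbf z\cdot K_m\omega}{n\nu},\qquad \omega^\perp=\omega-w\mathbf z,\qquad \phi^\perp=\phi-w\rr .
\]
Note that $\mathbf z\cdot K_m\omega^\perp=0$.

\begin{Lem}\label{Lem-flux}
If $|U-\Ub_m|\le\e$ and $|\Ut-\Ub_m|\le C\delta$, with $\delta\le\e$ small, then, with absolute constants, $|\omega^\perp|\le C(|\phi^\perp|+\e|w|)$ and
\begin{equation}\label{flux}
q-\lambda_3(\Ut)\eta\le\frac n3w^3-c|\phi^\perp|^2+C(\delta^2w^2+w^4).
\end{equation}
\end{Lem}

\begin{proof}
We have $\omega=z'(\Ub_m)\phi+O((\delta+|\phi|)|\phi|)$. This gives the first bound, and also
\[
|\phi^\perp|\le C\operatorname{dist}(\phi,\R\rr_3(\Ut))+C(\delta+|\phi|)|\phi| .
\]
The gradient of $q-\lambda_3(\Ut)\eta$ in $U$ is $(Z(U)-Z(\Ut))^T(A(U)-\lambda_3(\Ut))$. As $\lambda_3$ is the largest eigenvalue, the quadratic term in the Taylor expansion is at most $-c\operatorname{dist}(\phi,\R\rr_3(\Ut))^2$. Since $Z'\rr\cdot F''(\rr,\rr)=n\nabla\lambda_3\cdot\rr=n$ at $\Ub_m$, the cubic term is $\frac n3w^3+O(|\phi^\perp||\phi|^2+\delta|\phi|^3)$. Young's inequality gives \eqref{flux}.
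\end{proof}

We return to the ansatz \eqref{ansatz}. Let $x_\lambda$ be the point where $g=\lambda$, and put $X^+=X+x_\lambda+1/\delta$. Then $X^+\le X+L$ for small $\delta$. The a priori assumption is
\begin{equation}\label{AP}
\sup_{x\ge b}|U-\Ub_m|\le\e,\qquad \int_b^\infty|\phi|^2dx\le1,\qquad \int_{X^+}^\infty|U-U_r|^2dx\le\delta .
\end{equation}
Nothing is assumed for $x<b$. By \eqref{X0}, the inequalities are strict at $t=0$, where $\int_b^\infty|\phi|^2\le C\delta^2L$. Since $a'=\lambda a^2g'$ and $|S'|\le C\delta g'$, Young's inequality shows that under \eqref{AP}
\begin{equation}\label{Ybd}
Y\ge-C,\qquad \int_b^\infty a'|\phi|^2dx\le C\delta^2(1+Y_+),
\end{equation}
with $C$ independent of $\lambda$.

\begin{Lem}\label{Lem-err}
Assume \eqref{AP}. Test \eqref{rel} against a bounded Lipschitz weight supported in $x\ge b$. If $Z(\Ut)_x$, $z(\Ut)_x$, $\V(\Ut)_x$ and $\Rs$ are replaced by $Z(S)_x$, $z(S)_x$, $\V(S)_x$ and $-\beta S'$, the result changes by at most $\delta\G+C_\delta\varpi$.
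\end{Lem}

\begin{proof}
We have $|z(\Ut)_x-z(S)_x|\le C\varpi_1$, and $\int_I|\V(\Ut)_x-\V(S)_x|\le C\varpi_1$ on unit intervals $I$. Sum the inequality $\sup_I|\omega|^2\le C\int_I(|\omega|^2+|\omega||\omega_x|)$ over such intervals. The corresponding errors are then at most $C\varpi_1(1+\G^{1/2})$. Next, with $\mathcal F=F-\V$ and $\chi_0$ evaluated at $x-X$,
\[
\Rs+\beta S'=-\dot X\chi_0'\Pi_r+\big(\mathcal F(\Ut)-\mathcal F(S)\big)_x-\chi_0\mathcal F(U_r)_x .
\]
This vanishes for $x<X$. For $x>X+1$, every term contains both a factor $\Pi_r$ and a factor $S-\Ub_r$, or derivatives of them. Its $L^1$ norm is thus at most $C_\delta\varpi_1+C\varpi_0|\dot X|$. We conclude by \eqref{speed} and the choice of $T_0$.
\end{proof}

The functional to be estimated is
\[
\mathcal E(t)=\int_0^\infty\big[\chi(x-b)\,a\eta+(1-\chi(x-b))\,\eta_m\big]dx .
\]
We write $\mathcal E_3,\G_3$ for $\mathcal E,\G$, and $\mathcal E_1,\G_1$ for their mirror images.

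\begin{Thm}\label{Thm-ent}
Under the assumptions of Theorem~\ref{Thm}, \eqref{AP} and its mirror image hold for all $t\ge0$, and
\[
\sup_{t\ge0}(\mathcal E_1+\mathcal E_3)+\int_0^\infty(\G_1+\G_3)\,dt<\infty .
\]
\end{Thm}

\section{A priori estimates}

\begin{Prop}[A priori estimates]\label{Prop}
The absolute constants $\lambda,K_0,\e,\iota,\delta_0$ can be chosen as follows. If \eqref{AP} holds on $[0,T]$, then it holds at time $T$ with the right-hand sides halved, and
\begin{equation}\label{main}
\mathcal E(T)+c\int_0^T\G\,dt\le\mathcal E(0)+1+\int_0^TJ_m(0,t)\,dt .
\end{equation}
\end{Prop}

Theorem~\ref{Thm-ent} follows by continuity, since the fluxes at $x=0$ cancel when \eqref{main} is added to its mirror image. We prove the proposition in four lemmas. Each assumes \eqref{AP} on $[0,T]$, and so applies to every shorter interval as well.

\begin{Lem}\label{Lem-ahead}
Let $\hat\omega=z(U)-z(U_r)$. If $\lambda$ is close enough to $1$, then
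\[
\int_{X^+(T)}^\infty|U-U_r|^2(T)\,dx+\int_0^T\!\!\int_{X^+(T)}^\infty|\hat\omega_x|^2\,dxdt\le\frac\delta2 .
\]
\end{Lem}

\begin{proof}
The constants in this proof do not depend on $\lambda,K_0,\e,\iota$. Since $s-\lambda_3(\Ub_r)=\delta+O(\delta^2)$, the definition of $\Theta$ makes $X$ supersonic:
\[
V:=\dot X-\lambda_3(\Ub_r)\ge\tfrac15\delta(1+Y_+^2).
\]
For a small $k>0$, set
\[
\varphi=\frac{\chi_1^2}{1+e^{-k\delta(x-x_*)}},\qquad \chi_1=\chi_0\big(\delta(x-X-x_\lambda)\big),\qquad x_*(t)=X(t)+x_\lambda+\frac12\int_t^TV .
\]
Then $\varphi_x\ge0$ and $\varphi_t\le-(\lambda_3(\Ub_r)+V/2)\varphi_x$. Use \eqref{rel} and \eqref{flux} with the exact solution $U_r$ as reference state. Terms containing derivatives of $U_r$ are estimated as in Lemma~\ref{Lem-err}, now with the weighted dissipation in place of $\G$. With $N=\int(\varphi|\hat\omega_x|^2+\delta\varphi_x|\hat\omega|^2)dx$, we get
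\begin{equation}\label{ah}
\frac d{dt}\int\varphi\,\eta(U|U_r)\,dx+cN\le C\int\varphi_x\big(|\hat\omega|^3+|\hat\omega||\hat\omega_x|\big)dx+C\varpi .
\end{equation}

On $x>X^+$ we have $\varphi_x\le k\delta\varphi$ and $|\varphi_{xx}|\le k\delta\varphi_x$. Hence on this half-line
\[
\int\varphi_x|\hat\omega||\hat\omega_x|\le\sqrt k\,N,\qquad \sup\varphi_x|\hat\omega|^2\le3\sqrt k\,N .
\]
The third bound in \eqref{AP} then gives $\int\varphi_x|\hat\omega|^3\le Ck^{1/4}N$. We fix $k$ so that these terms are absorbed.

On $J=[X+x_\lambda,X^+]$ we have $\varphi\asymp\varphi_0\chi_1^2$ and $\varphi_x\le C\delta\varphi_0\chi_1$, where $\varphi_0(t)=\exp(-\frac{k\delta}2\int_t^TV)$. Let $m=\delta^{-1}\int_J|\hat\omega|^2$. Since
\[
\sup_J\chi_1|\hat\omega|\le C\delta\sqrt m+\delta^{-1/2}\|\chi_1\hat\omega_x\|_{L^2(J)},
\]
the contribution of $J$ to the right side of \eqref{ah} is at most $\frac c4N+C\varphi_0\delta^3(m+m^2)$. On $J$ we have $a'\asymp\delta/(1-\lambda)$ and $|S-\Ub_r|\le C\delta(1-\lambda)$. So \eqref{Ybd} gives $m\le C(1-\lambda)(1+Y_+)$, and
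\[
\int_0^T\varphi_0\delta^3(m+m^2)\,dt\le C(1-\lambda)\delta\int_0^T\delta V\varphi_0\,dt\le C(1-\lambda)\delta .
\]
Finally, $\varphi\ge\frac12$ for $x\ge X^+(T)$ and $t\le T$. By \eqref{X0} and the choice of $T_0$, the quantity in the lemma is at most $C(1-\lambda)\delta+C\delta^2$. This fixes $\lambda$.
\end{proof}

\begin{Lem}\label{Lem-window}
For every unit interval $I\subset[b(T)+\iota,\infty)$,
\[
\int_{b(T)+\iota}^\infty|\phi|^2(T)\,dx+\int_0^T\!\!\int_I\D\,dxdt\le C\delta^{1/16}.
\]
\end{Lem}

\begin{proof}
Consider the curve
\[
\mathsf x(t)=X(t)-L-\ell(T)+\int_t^T(8\delta+\delta^{-7/4}\G).
\]
It satisfies $\mathsf x(T)=b(T)$ and $\dot{\mathsf x}\ge s-9\delta$. Also $\mathsf x\ge b$, because $\dot\ell\le\delta$. Let $t_1$ be the time at which $\mathsf x=X+L$, or $t_1=0$ if there is none. With $d=2L+\ell(T)$,
\begin{equation}\label{len}
\int_{t_1}^T(8\delta+\delta^{-7/4}\G)\,dt\le d .
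\end{equation}

We test \eqref{rel} against $\chi(x-\mathsf x)$ on $[t_1,T]$. By \eqref{flux}, $q-\dot{\mathsf x}\eta\le C(\delta|\omega|^2+|\omega|^3)$. By the definition of $\G$, there is a point within $1/\delta$ of $X$ where $|\omega|^2\le C\G/\delta$. Hence $|\omega|^2\le Cd\,\G$ on $[\mathsf x,\mathsf x+\iota]$. The second bound in \eqref{AP} also gives $|\omega|^4\le C\G$. The terms containing $\chi'$ are therefore at most $C(\delta d+\sqrt d)\G$.

By \eqref{Ybd} and $\int_b^\infty g'|\phi|\le C\sqrt\delta$, the term containing $\beta$ is at most
\[
C\delta^3|\Theta(Y)|\Big(\delta^{-2}\!\int_b^\infty g'|\phi|^2\Big)^{1/2}+C\delta^{-1/4}\G\le C\delta^{-1/4}\G .
\]
Here we used $\Theta^2\le CY\Theta$ when $Y\le1$, and \eqref{Ybd} when $Y\ge1$. The other terms containing $S'$ or $S''$ are $O(\G)$. With Lemma~\ref{Lem-err},
\[
\frac d{dt}\int\chi(x-\mathsf x)\eta+c\int\chi(x-\mathsf x)|\omega_x|^2\le C(\delta d+\sqrt d)\G+C_\delta\varpi .
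\]

If $\ell(T)\le L$, then \eqref{len} gives
\[
(\delta d+\sqrt d)\int_{t_1}^T\G\le CL^{3/2}\delta^{7/4}=C\delta^{1/16}.
\]
If $\ell(T)>L$, then \eqref{len} gives $\delta(T-t_1)\le\frac38\ell(T)$, so $\ell\ge\ell(T)/2$ on $[t_1,T]$. Since $\G=(\delta-\dot\ell)/\ell^3$, we get $\int_{t_1}^T\G\le C\ell(T)^{-2}$, and the same product is at most $C/L$.

At time $t_1$ the entropy is at most $C\delta+C\delta^2L$, by Lemma~\ref{Lem-ahead} or \eqref{X0}. This bounds $\phi(T)$, and also $\int_{t_1}^T\int_I|\omega_x|^2$, because $\mathsf x$ is increasing. If $t_1>0$, then $I\subset[X^+(t_1),\infty)$, and Lemma~\ref{Lem-ahead} covers $[0,t_1]$. To pass from $\omega_x,\hat\omega_x$ to $\D$, use the choice of $T_0$ and the bound $\int_0^T\int_I|S'|^2\le C\delta^3$, which holds since $\dot X\ge s/2$.
\end{proof}

The interval $[b,b+\iota]$ contributes at most $4\e^2$ to $\int_b^\infty|\phi|^2$. So the second and third bounds in \eqref{AP} have been improved. We turn to the first.

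\begin{Lem}\label{Lem-sup}
If $\iota$ is small in terms of $\e$, then $|U(x,T)-\Ub_m|\le\e/2$ for $x\ge b(T)$.
\end{Lem}

\begin{proof}
Let $M$ be an absolute bound for $v^{\pm1},\theta^{\pm1},|u|$ near $\Ub_m$, and put $\varrho=\min\{\frac14,\lambda_3(\Ub_m)\tau(M)/16\}$. We take $\iota\le\varrho$. Let $t'\ge0$ be the first time with $b(t')\ge b(T)-4\varrho$. By \eqref{speed},
\[
T-t'\le\tau(M),\qquad \int_{t'}^T\G\,dt\le\delta^{7/4}.
\]
Since $\G$ contains the dissipation on both sides of $b$, there is $x_0\in[b(T)-3\varrho,b(T)-2\varrho]$ with $\int_{t'}^T\D(x_0,t)\,dt\le1$. By \eqref{AP} if $t'>0$, and by \eqref{X0} if $t'=0$, Lemma~\ref{Lem-half} applies on $[x_0,\infty)\times[t',T]$. For $t\le t'$ we use \eqref{AP} and Lemma~\ref{Lem-window} at time $t'$.

Thus the hypothesis of Lemma~\ref{Lem-reg} holds on $[0,T]$ for $I=[x-\varrho,x+1+\varrho]$ and every $x\ge b(T)$. It follows that $\|U_x(T)\|_{L^2(x,x+1)}\le M_1$, where $M_1$ is independent of $\e,\iota,\delta$. Interpolating with Lemma~\ref{Lem-window}, and using H\"older continuity on $[b(T),b(T)+\iota]$, we get
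\[
\sup_{x\ge b(T)}|U(x,T)-\Ub_m|\le M_1\sqrt\iota+C\delta^{1/64}\le\e/2 .\qedhere
\]
\end{proof}

\begin{Lem}\label{Lem-contr}
If $K_0$ is large and $\e$ is small, both in terms of $\lambda$, then \eqref{main} holds.
\end{Lem}

\begin{proof}
\emph{Step 1. The cut at $b$.} Let $\mathfrak T$ denote terms bounded by a fixed power of $1/\delta$ times $e^{-c\delta(L+\ell)}(1+\G+|\dot\ell|)$. We have $\delta=\dot\ell+\ell^3\G$, $\ \int_0^Te^{-c\delta\ell}\dot\ell\,dt\le C/\delta$ and $\ell^3e^{-c\delta\ell}\le C\delta^{-3}$. As $\delta L=\delta^{-1/8}$, it follows that
\begin{equation}\label{tail}
\int_0^T|\mathfrak T|\,dt\le\delta\Big(1+\int_0^T\G\,dt\Big).
\end{equation}
For $x\le b+1$, the functions $a-1$ and $\Ut-\Ub_m$ and their derivatives are $O(e^{-c\delta(L+\ell)})$. So on $[b,b+\iota]$ the densities, fluxes and dissipations in \eqref{ent} and in $a$ times \eqref{rel} agree up to this factor. By \eqref{speed} and Lemma~\ref{Lem-err},
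\begin{equation}\label{Eprime}
\mathcal E'\le J_m(0,t)-\int_0^b\D\,dx-2n\delta^2\beta Y+\mathcal H+C\delta\G+C_\delta\varpi+\mathfrak T,
\end{equation}
where
\[
\mathcal H=\int_b^\infty\big[a'(q-s\eta)-aZ(S)_x\cdot F(U|\Ut)-(a\omega)_x\cdot K(U)\omega_x\big]dx .
\]
We have bounded the terms containing $K(U)-K(\Ut)$ or $\V(S)_x$ by $C\int\delta g'|\phi|(|\omega_x|+\delta|\phi|)\le C\delta\G$.

\emph{Step 2. Expansion of $\mathcal H$.} Extend $w$ by a constant to $x<b$, and write $w=2\delta\rho f(g)$ with $\rho=1-\lambda g=1/a$. The extension changes the integrals below by $\mathfrak T$. Put
\[
\mathcal P=\int_b^\infty g'|\phi^\perp|^2dx,\qquad \mathcal Q=\int_b^\infty|\omega^\perp_x|^2dx .
\]
Then
\begin{equation}\label{Gbd}
\int_b^\infty\big(|\omega_x|^2+\delta g'|\phi|^2\big)dx\le C\big(\delta^3\mathcal M(f)+\mathcal P+\mathcal Q\big).
\end{equation}
By Lemmas~\ref{Lem-shock} and~\ref{Lem-flux},
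\begin{align*}
\mathcal H\le{}&n\int_b^\infty\Big[a'\Big(\frac\delta2(1-2g)w^2+\frac{w^3}3\Big)+\delta ag'w^2-\nu(aw)_xw_x\Big]dx-c\mathcal P-c\mathcal Q\\
&+C\int_b^\infty\Big[g'\big(|\phi^\perp|+\e|w|\big)\big(\delta|\phi|+|\omega_x|\big)+\e g'|w|^3+\e|\omega_x|^2\Big]dx .
\end{align*}
Since $g'\le C\delta$ and $\sqrt\delta\le\e$, the second line is at most $C\e(\delta^3\mathcal M(f)+\mathcal P+\mathcal Q)$. In the variable $g$, the terms without derivatives of $w$ in the first integral give
\[
4n\delta^3\int_0^1\Big[\frac\lambda2(1-2g)f^2+\frac{2\lambda}3\rho f^3+\rho f^2\Big]dg .
\]
Up to $O(\delta^4\mathcal M(f))$, the remaining term gives
\[
-4n\delta^3\int_0^1g(1-g)f_g(\rho f)_g\,dg=-4n\delta^3\int_0^1\Big[\rho g(1-g)f_g^2+\frac\lambda2(1-2g)f^2\Big]dg .
\]
Their sum is $4n\delta^3\mathcal B(f)$. For $\e$ small in terms of $\lambda$, Lemma~\ref{Lem-P} yields
\begin{equation}\label{H}
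\mathcal H\le4n\delta^3\Psi(y(f))-c\big(\delta^3\mathcal M(f)+\mathcal P+\mathcal Q\big)+\mathfrak T .
\end{equation}

\emph{Step 3. The shift.} Since $Y\ge-C$,
\begin{equation}\label{sh}
-2n\delta^2\beta Y\le-2n\delta^3Y\Theta(Y)+C\delta^{1/4}\G .
\end{equation}
We claim that, for $K_0$ large in terms of $\lambda$,
\begin{equation}\label{Psi}
\Psi(y(f))\le\tfrac7{15}Y\Theta(Y)+C\delta^{-2}\mathcal P+C\e^2\mathcal M(f)+\mathfrak T .
\end{equation}
If $Y\ge1$, then \eqref{Ybd} gives $|y(f)|\le CY$, and \eqref{Psi} follows. Let $Y\le1$, so that $\int_b^\infty g'|\phi|^2\le C\delta^2$. The integrand of $2n\delta^2Y$ equals
\[
n\big(\tfrac12a'w^2+2\delta ag'w\big)+O\big(g'(\delta+|\phi|)(|\phi^\perp|+\e|w|)\big).
\]
Hence $e=|Y-y(f)|$ satisfies $e^2\le C\delta^{-2}\mathcal P+C\e^2\mathcal M(f)+\mathfrak T$. If $e\ge|Y|/20$, then $\Psi(y(f))\le Ce^2$. Otherwise $\Psi(y(f))\le2C_\lambda Y^2$, and also $\Psi(y(f))\le\frac7{20}|Y|$ when $Y<0$. As $\frac7{20}=\frac7{15}\cdot\frac34$, this proves \eqref{Psi}.

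Since $4\cdot\frac7{15}<2$, the estimates \eqref{Eprime}--\eqref{Psi} give
\[
\mathcal E'+c\,\G\le J_m(0,t)+C_\delta\varpi+\mathfrak T .
\]
Now integrate and use \eqref{tail}. The width $\iota$ entered only through $\mathfrak T$ and Lemma~\ref{Lem-err}, so the order of the choices is consistent.
\end{proof}

\section{Proof of Theorem \ref{Thm}}

We return to the original time variable and consider only large $t$. Constants may now depend on the data and on $\delta_1,\delta_3$.

\subsection{Convergence to the composite wave}
Each reference shock moves with speed bounded away from zero. So Theorem~\ref{Thm-ent} bounds $\sup_t\int_I\eta_m+\iint_I\D$ uniformly over unit intervals $I$. By Lemma~\ref{Lem-reg},
\begin{equation}\label{ul}
\sup_{t,I}\|(\ln v,u,\ln\theta)(t)\|_{H^1(I)}<\infty .
\end{equation}

Since $Y$ is bounded, $\Theta(Y)^2\le C\G$, and thus $\beta\in L^2+L^1$. Let $X_3(t)=\int_t^{t+1}X-s_3/2$, define $X_1$ in the same way, and put $\beta_i=\dot X_i-s_i$. Then $\beta_3$ and $X_3-X$ belong to $L^2$ and tend to zero, and likewise on the left. From now on
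\[
S^*=S_1(x-X_1)+S_3(x-X_3)-\Ub_m,\qquad \Ut=S^*+\Pi,\qquad \kk=|S_1'(x-X_1)|+|S_3'(x-X_3)|,
\]
and $\phi=U-\Ut$, $\ \psi=u-\tilde u$, $\ \zeta=\theta-\tilde\theta$.

This $\Ut$ differs from the reference states in $\mathcal E_1,\mathcal E_3$ in three ways: by the change of the curves, by tails of the profiles, and by $\Pi$ on $|x|\le C(1+t)$. By \eqref{tail} and Lemma~\ref{Lem-per}, the $H^1$ norms of all these differences are bounded and square integrable in time. Hence Theorem~\ref{Thm-ent} and \eqref{ul} give
\begin{equation}\label{L2}
\phi\in L^\infty_tL^2_x,\qquad \psi_x,\ \zeta_x,\ \kk^{1/2}\phi\in L^2_{t,x}.
\end{equation}
The residual of $\Ut$ is $\Rs=-\sum\beta_iS_i'+\Rs^0$, where
\[
\|\Rs^0\|_{L^1\cap L^2}+\|\p_x\Rs^0_1\|\le C\big(e^{-ct}+(1+t)\varpi_1\big)\in L^1_t\cap L^2_t .
\]

\begin{Lem}\label{Lem-H1}
We have $\phi_x\in L^2_{t,x}$ and $\|\phi_x(t)\|+\|\phi(t)\|_{L^\infty}\to0$.
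\end{Lem}

\begin{proof}
The function $h=\p_x\ln(v/\tilde v)$ satisfies
\[
\mu h_t-\psi_t+ph=p\,\p_x\ln(\theta/\tilde\theta)+(p-\tilde p)\tilde p_x/\tilde p+\Rs_2-\mu(\Rs_1/\tilde v)_x .
\]
Multiply by $h$, and use
\[
-\int\psi h_t=\int\psi_x\Big(\frac{u_x}v-\frac{\tilde u_x+\Rs_1}{\tilde v}\Big),\qquad \big\||\Pi_x||\phi|\big\|\le C\varpi_0\|\phi\|_{H^1}.
\]
By \eqref{L2}, $\frac d{dt}\int(\frac\mu2h^2-\psi h)+c\|h\|^2$ is bounded above by an integrable function. So $h\in L^\infty_tL^2_x\cap L^2_{t,x}$, and $\phi_x\in L^2_{t,x}$.

Next multiply the equations for $\psi,\zeta$ by $-\psi_{xx},-\zeta_{xx}$. By \eqref{ul}, $\||U_x|f\|^2\le C(\|f\|^2+\|f\|\|f_x\|)$ for all $f\in H^1$. Therefore
\[
\frac d{dt}\|(\psi,\sqrt{c_v}\zeta)_x\|^2+c\|(\psi,\zeta)_{xx}\|^2\le C\big(\|\phi_x\|^2+\|\kk\phi\|^2+\|\Rs\|^2+\varpi_1^2\|\phi\|_{H^1}^2\big).
\]
By Gronwall's inequality the right side is integrable. Together with $(v-\tilde v)_{xt}=\psi_{xx}-\p_x\Rs_1$, this shows that $\|(v-\tilde v,\psi,\sqrt{c_v}\zeta)_x\|^2$ is integrable and that its derivative is bounded above by an integrable function. It therefore tends to zero.
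\end{proof}

\begin{Lem}\label{Lem-L2}
Let $w_i=\lb_i(S^*)\phi$ and $e_i=w_i^2/2$. Then
\begin{equation}\label{ei}
\p_te_i+\p_x\big(\lambda_i(S^*)e_i+f_i\big)=r_i,\qquad |f_i|\le C|w_i|(|\phi|^2+|\ee|),
\end{equation}
with $\ee\in L^2_{t,x}$ and $r_i\in L^1_{t,x}$. Moreover $\|\phi(t)\|\to0$.
\end{Lem}

\begin{proof}
Since $\int|\phi|^6\le C\|\phi\|^4\|\phi_x\|^2$, we can write
\[
\phi_t+\big(A(S^*)\phi+\tfrac12F''(S^*)(\phi,\phi)+\ee\big)_x=-\Rs,\qquad \ee\in L^2_{t,x}.
\]
Multiply by $w_i\lb_i(S^*)$. Among the cubic terms, $w_i^2\p_xw_i$ is a derivative, and $w_j^2\p_xw_i=\p_x(w_j^2w_i)-2w_iw_j\p_xw_j$ for $j\ne i$. This gives \eqref{ei} with
\[
|r_i|\le r_0+C|\phi_x|\sum_{j\ne k}|w_jw_k|,\qquad r_0\in L^1_{t,x}.
\]
For $j>k$, differentiate the bounded interaction potential $\iint_{x<x'}e_j(x)e_k(x')\,dxdx'$, in the spirit of Glimm. The leading term is $-\int(\lambda_j-\lambda_k)e_je_k$, and $|f_j|e_k+|f_k|e_j\le C|w_jw_k|(|\phi|^3+|\ee|)$. So $Q_T=\sum_{j>k}\int^T\!\!\int w_j^2w_k^2$ satisfies $Q_T\le C+C\sqrt{Q_T}$. Hence $Q_\infty<\infty$ and $r_i\in L^1_{t,x}$. In particular each $\int e_i\,dx$ has a limit.

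Let $\Delta=|x-X_3|+(X_1-x)_+$. By \eqref{RH}, there is $c>0$ such that $\Delta_t+\lambda_3(S^*)\Delta_x\le-c$ for large $t$, except within a fixed distance of $X_1$ and $X_3$. Test \eqref{ei} on $[t_0,T]$ against $\varphi=\min\{1,(\Delta+ct)/(cT)\}$, which equals $1$ at $t=T$:
\[
\int e_3(T)\le\int\varphi e_3(t_0)+\frac CT\int_{t_0}^T\big(\|\phi\|_{L^\infty}+\|\ee\|\big)dt+\int_{t_0}^\infty\!\!\int|r_3| .
\]
Letting $T\to\infty$ and then $t_0\to\infty$ gives $\|w_3\|\to0$. By symmetry $\|w_1\|\to0$.

For the second family consider $\Sigma=\mathfrak s(U)-\mathfrak s(\Ut)$. Since $\mathfrak s_t=(\kappa\theta_x/(v\theta))_x+\D$,
\[
\Sigma_t=\p_x\ee'+\kk^{1/2}\ee''+r',\qquad \Sigma_x,\ee',\ee''\in L^2_{t,x},\quad r'\in L^1_t(L^1_x+L^2_x).
\]
Let $j_T$ be a mollifier of width $\sqrt T$. Integrate over $[t_0,T]$, convolve with $j_T$, and use $\sup_x\int\kk\,dt\le C$. With norms taken over $t>t_0$,
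\[
\|\Sigma(T)\|\le C\sqrt T\,\|\Sigma_x(T)\|+\|j_T*\Sigma(t_0)\|+C\|(\ee',\ee'')\|_{L^2_{t,x}}+C\|r'\|_{L^1_t(L^1_x+L^2_x)}.
\]
The first term tends to zero along a sequence $T\to\infty$, and the second tends to zero. So $\liminf\|\Sigma\|=0$. As $\nabla\mathfrak s\cdot\rr_2\ne0$, we have $|\phi|\le C(|w_1|+|w_3|+|\Sigma|)$ for large $t$. The limit of $\sum\int e_i$ is therefore zero.
\end{proof}

Part (i) of Theorem~\ref{Thm} is proved.

\subsection{Convergence of the shifts}
Assume the hypothesis of part (ii). Let
\[
\mathcal U(x,t)=\int_0^xU_0\,dy+\int_0^t(\V-F(U))(x,\tau)\,d\tau,
\]
so that $\mathcal U_x=U$. Let $\mathbf m_i$ be the integral over $\R$ of $S_i$ minus the step function at $0$ with the same end states. Define
\begin{gather*}
\mathbf d_l=\mathbf c_l-\int_{-\infty}^0(U_0-U_{0l}),\qquad \mathbf d_r=\mathbf c_r+\int_0^\infty(U_0-U_{0r}),\qquad \mathbf d_m=\mathbf d_l+\mathbf m_1-\xi_1[U]_1,\\
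\Phi^k=\mathcal U-\Ub_kx+F(\Ub_k)t-\mathbf d_k,\qquad k=l,m,r .
\end{gather*}
By \eqref{xi}, $\mathbf d_r-\mathbf d_m=\mathbf m_3-\xi_3[U]_3+\xi_2\rr_2(\Ub_m)$.

Let $\mathcal U_r$ be defined like $\mathcal U$, with $U_r$ in place of $U$. For fixed $t$, $\mathcal U-\mathcal U_r\to\int_0^\infty(U_0-U_{0r})$ as $x\to\infty$. Moreover $\mathcal U_r-\Ub_rx+F(\Ub_r)t$ is periodic, has derivative $\Pi_r$, and its average tends to $\mathbf c_r$. The same holds on the left, so
\begin{equation}\label{far}
\limsup_{x\to+\infty}|\Phi^r(x,t)|+\limsup_{x\to-\infty}|\Phi^l(x,t)|\to0\quad\text{as }t\to\infty .
\end{equation}

Choose $\Lambda(t)\uparrow\infty$ so slowly that $\dot\Lambda\to0$ and $\Lambda\|U-S^*\|_{L^\infty}\to0$. Put $y_i=X_i-s_it-\xi_i$. Integrating $U$ across each shock and using \eqref{RH}, we find
\begin{equation}\label{jump}
\begin{aligned}
\Phi^m(X_1+\Lambda,t)-\Phi^l(X_1-\Lambda,t)&=-y_1[U]_1+o(1),\\
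\Phi^r(X_3+\Lambda,t)-\Phi^m(X_3-\Lambda,t)&=-y_3[U]_3-\xi_2\rr_2(\Ub_m)+o(1).
\end{aligned}
\end{equation}
Let $\Omega_l(t),\Omega_m(t),\Omega_r(t)$ be the three components of $\{x:|x-X_i|\ge\Lambda,\ i=1,3\}$. For $j=1,3$, let $m_j(t)$ be the value of $|\lb_j(\Ub_m)\Phi^m|$ at the end of $\Omega_m(t)$ through which the $j$-characteristics enter. This is the end next to the other shock.

\begin{Lem}\label{Lem-max}
For $k=l,r$ we have $\sup_{\Omega_k(t)}|\Phi^k|\to0$. For $j=1,3$,
\[
\sup_{\Omega_m(T)}|\lb_j(\Ub_m)\Phi^m|\le C+\sup_{t\le T}m_j,\qquad \limsup_{T\to\infty}\sup_{\Omega_m(T)}|\lb_j(\Ub_m)\Phi^m|\le\limsup_{t\to\infty}m_j .
\]
\end{Lem}

\begin{proof}
Fix one region $\Omega$, with state $\Ub$ and potential $\Phi$, and one family $j$, with $j\ne2$ if $\Omega=\Omega_m$. Evaluate $\lambda_i,\lb_i,\rr_i$ at $\Ub$, and let $B_{ji}=\lb_jB(\Ub)\rr_i$. Then $B_{jj}>0$, because $z'\rr_j\ne0$. By \eqref{RH}, the $j$-characteristics leave $\Omega$ transversally at each end, except for the entry end of $\Omega_m$, where they enter transversally.

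With $\mathsf u_i=\lb_i(U-\Ub)$, put
\[
W=\pm\Big(\lb_j\Phi+\sum_{i\ne j}\frac{B_{ji}}{\lambda_i-\lambda_j}\mathsf u_i\Big).
\]
We have $\Phi_t+F(U)-F(\Ub)=\V$ and $(\p_t+\lambda_j\p_x)\mathsf u_i=(\lambda_j-\lambda_i)\p_x\mathsf u_i+\lb_i\V_x+O(|U-\Ub||U_x|)$. So the correction cancels the off-diagonal viscous terms, and
\begin{equation}\label{W}
W_t+\lambda_jW_x-B_{jj}W_{xx}=O(W_x^2+H)+\p_xO(|U_x|),\qquad H=|U_x|^2+\sum_{i\ne j}\mathsf u_i^2 .
\end{equation}
For $t_0\le t\le T$ and $x_0\in\R$, consider the adjoint kernel
\[
G=\frac1{\sqrt{4\pi B_{jj}(T+1-t)}}\exp\Big(-\frac{(x-x_0+\lambda_j(T-t))^2}{4B_{jj}(T+1-t)}\Big).
\]
We claim that, uniformly in $(x_0,T)$,
\begin{equation}\label{Kato}
\int_{t_0}^T\!\!\int_{\Omega(t)}\big(GH+|G_x||U_x|\big)dxdt\to0\quad\text{as }t_0\to\infty .
\end{equation}
For $i\ne j$, test \eqref{ei} against $\int_{-\infty}^xG$. Since $\lambda_i(S^*)-\lambda_j$ has a fixed sign and is bounded away from zero,
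\[
\int_{t_0}^T\!\!\int Gw_i^2\le C\sup_{t\ge t_0}\|\phi\|^2+C\int_{t_0}^\infty\big(\|r_i\|_{L^1}+\|\phi\|_{L^\infty}^4+\|\ee\|^2+\|\p_xw_i\|^2\big)dt\to0 .
\]
The terms with $\phi_x$ are small because $G\le C$ and $\|G_x\|_{L^2_{t,x}}\le C$. Those with $\Pi$ are at most $C\int_{t_0}^\infty\varpi_0$. For the tail of an adjacent shock $X_i$, transversality gives $\sup_y\int(G+|G_x|)(X_i(t)+y,t)\,dt\le C$, so it contributes $O(e^{-c\Lambda(t_0)})$. The tail of a non-adjacent shock is $O(e^{-ct})$. This proves \eqref{Kato}.

We remove the term $W_x^2$ by a transform of Cole--Hopf type. Let
\[
\Gamma(W)=e^\xi-1-\xi,\qquad \xi=N(W-m_0)_+ .
\]
Then $N\Gamma'\le\Gamma''\le C(1+\Gamma)$. If $\Omega=\Omega_m$, we require $W\le m_0$ within distance $1$ of the entry end during $[t_0,T]$. Test \eqref{W} against $G\Gamma'(W)$ times a cut-off of $\Omega(t)$ with transitions of length $1$. For a fixed large $N$, the term $B_{jj}G\Gamma''W_x^2$ absorbs all interior terms containing $W_x$.

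The entry end contributes nothing. If $x_0\in\Omega(T)$ has distance at least $D$ from the ends, the center of $G$ has distance at least $D+c(T-t)$ from an exit end. Such an end thus contributes $O(e^{-cD})(1+\sup\Gamma)$. Also, the oscillation of $W$ over subintervals of $\Omega$ of length $2D$ tends to zero as $t\to\infty$.

Let $\gamma_*(t)=\sup_{\Omega(t)}\Gamma(W)$ and $\epsilon>0$. Taking first $D$ and then $t_0$ large, independently of $m_0$, we obtain from \eqref{Kato}
\begin{equation}\label{gam}
\gamma_*(T)\le2\sup_{x_0}\int_{\Omega(t_0)}G\,\Gamma(W)\,dx\Big|_{t=t_0}+\epsilon\Big(1+\sup_{[t_0,T]}\gamma_*\Big).
\end{equation}

First take $\epsilon=\frac12$ and $m_0=1+\sup_{\Omega(t_0)}|W|+\sup_{t\le T}m_j$, where $m_j:=0$ in the outer regions. Applying \eqref{gam} at all times up to $T$ gives $\gamma_*\le1$. This is the bound with the constant $C$, and it also shows that $W$ is bounded in the outer regions.

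Now suppose that $m_j$ is bounded, so that $W$ is bounded, and take any $m_0>\limsup m_j$. For large $t_0$, the function $\Gamma(W(t_0))$ has bounded support in $\Omega(t_0)$, by \eqref{far}. The first term in \eqref{gam} then tends to zero as $T\to\infty$. Hence $\limsup\gamma_*\le C\epsilon$ for every $\epsilon>0$, which gives the remaining assertions.
\end{proof}

For weak shocks, $|\lb_i(\Ub_m)[U]_i|\ge c\delta_i$ and $|\lb_j(\Ub_m)[U]_i|\le C_0\delta_i^2$ for $j\ne i$, with absolute constants. Put $\mathsf y=\delta_1|y_1|+\delta_3|y_3|$. For small $\delta_0$, Lemma~\ref{Lem-max} and \eqref{jump} give $\mathsf y(T)\le C+\frac12\sup_{t\le T}\mathsf y$, so $\mathsf y$ is bounded. They then give $\limsup\mathsf y\le\frac12\limsup\mathsf y$. Hence $y_1,y_3\to0$, and Theorem~\ref{Thm} is proved. \qed

\section{Proof of Lemmas \ref{Lem-reg}--\ref{Lem-P}}

Let $\sigma=\mu u_x/v-p$, so that $u_t=\sigma_x$ and $\mu v_t=v\sigma+R\theta$. Suppose that $v$ is bounded above and below. Multiply the energy equation by $2E$ and the momentum equation by $4Nu^3$, with $N$ large. With $\mathsf h=1+E^2+Nu^4$ and $\mathsf g^2=\theta_x^2+u^2u_x^2$, we get
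\begin{equation}\label{E2}
\mathsf h_t+c\,\mathsf g^2\le\mathsf j_x+CE^3,\qquad |\mathsf j|\le C(E\mathsf g+E^{5/2}),\qquad |E_x|\le C\mathsf g\le CE\sqrt\D .
\end{equation}

\begin{proof}[Proof of Lemma \ref{Lem-reg}]
Let $D(t)=\int_I\D$. By Jensen's inequality, $\int_Iv\asymp\int_I\theta\asymp1$, and also $\int_Iu^2\le C$.

\emph{Step 1. Bounds for $v$.} Put $\Xi=\exp(-\frac1\mu\int_0^t\sigma)$. Then
\begin{equation}\label{Kaz}
v\,\Xi=v_0+\frac R\mu\int_0^t\theta\,\Xi\,d\tau,\qquad \mu\,\p_x\ln\Xi=u_0-u .
\end{equation}
Thus $\Xi(x,t)\asymp\Xi(x_1,t)$ on $I$, for a fixed $x_1\in I$. Let $\mathsf Y=1+\int_0^t\Xi(x_1,\tau)d\tau$. Integrating \eqref{Kaz} over $I$ gives $\mathsf Y'\asymp\mathsf Y$, and so
\[
v(x,t)\asymp\frac1{\mathsf Y(t)}\Big(1+\int_0^t\mathsf Y'(\tau)\theta(x,\tau)\,d\tau\Big).
\]
The oscillation of $\sqrt\theta$ on $I$ is at most $C(D\max_Iv)^{1/2}$. Hence $\max_Iv\le C+C\int_0^tD\max_Iv$, and $v\le C$ by Gronwall's inequality. The oscillation of $\ln\theta$ is at most $C\sqrt D$, so $\theta\ge c$ on $I$ outside a set of times of measure at most $M$. For $t\ge M+1$, the integral over $[t-M-1,t]$ gives $v\ge c$. For smaller $t$, $v\ge c/\mathsf Y\ge c$.

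\emph{Step 2. First derivatives.} We now shrink $I$ slightly at each estimate, and $\varphi$ denotes the corresponding cut-off. The last bound in \eqref{E2} gives $\max_IE\le C(1+D)$. So $m=\int\varphi^2\mathsf h$ satisfies
\[
m'+c\int\varphi^2\mathsf g^2\le C(1+D)(1+m),\qquad \int_t^{t+1}m\le C .
\]
By the uniform Gronwall lemma, $m+\int_t^{t+1}\!\int\varphi^2\theta_x^2\le C$. Testing the momentum equation against $\varphi^2u$ gives $\int_t^{t+1}\!\int\varphi^2u_x^2\le C$. Differentiating \eqref{Kaz} in $x$, we obtain
\[
\|v_x(t)\|_{L^2(I)}\le C+C\int_0^te^{-c(t-\tau)}\big(\|\theta_x\|_{L^2(I)}+\max_I\theta\big)d\tau\le C .
\]
Next,
\[
\Big|u_t-\frac\mu vu_{xx}\Big|\le C\big(|\theta_x|+(\theta+|u_x|)|v_x|\big),\qquad \Big|c_v\theta_t-\frac\kappa v\theta_{xx}\Big|\le C\big(|\theta_xv_x|+u_x^2+\theta|u_x|\big).
\]
Test the first equation against $-(\varphi^2u_x)_x$ and use $\|f\|_{L^\infty}^2\le2\|f\|\|f_x\|$ for $f=\varphi u_x$. This gives
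\[
\frac d{dt}\|\varphi u_x\|^2+c\|\varphi u_{xx}\|^2\le C\big(1+\|(u_x,\theta_x)\|^2_{L^2(I)}\big).
\]
Hence $\|\varphi u_x\|^2+\int_t^{t+1}\|\varphi u_{xx}\|^2\le C$. The same argument then bounds $\|\varphi\theta_x\|$.

\emph{Step 3. Lower bound for $\theta$.} Since $\sigma u_x\ge-R^2\theta^2/(4\mu v)$ and $\theta\le C$, the function $f=-\ln\theta$ satisfies $c_vf_t\le(\kappa f_x/v)_x+C$. It is bounded initially and bounded in $L^\infty_tL^1(I)$. The local maximum principle for subsolutions of uniformly parabolic equations in divergence form \cite[Ch.~III]{LSU} gives $f\le C$ on $I'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem-half}]
Take $x_0=t_0=0$. By continuity we may assume $v^{\pm1}\le2M$ on $[0,\infty)\times[0,t_1]$, provided we improve this bound. For $y\ge0$ let
\[
\varphi=e^{-|x-y|},\qquad m_y=\int_0^\infty\varphi\,\mathsf h,\qquad G_y=\int_0^\infty\varphi\,\mathsf g^2,\qquad m=\sup_ym_y\ge1 .
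\]
By the Sobolev inequality,
\begin{equation}\label{tr}
\sum_{i\ge0}\sup_{[i,i+1]}\varphi E^2\le C\big(m_y+\sqrt{m_yG_y}\big),\qquad \int_0^\infty\varphi E^3\le C\sqrt m\,\big(m_y+\sqrt{m_yG_y}\big).
\end{equation}
At $x=0$ we have $|\mathsf j|\le C(E^2\sqrt\D+E^{5/2})$ and $\varphi E^{5/2}\le C\int\varphi(E^{5/2}+E^{3/2}\mathsf g)$. So \eqref{E2}, \eqref{tr} and Young's inequality give
\[
m_y'+cG_y\le C\big(\D(0,t)+m\big)m_y .
\]
As long as $\int m\,dt\le1$, this yields $m+\int G_y\,dt\le C$. For small $\tau$ the bound therefore holds on all of $[0,t_1]$. By \eqref{tr}, $\int_0^{t_1}\sup_IE^2\,dt\le C\sqrt\tau$ for each unit interval $I\subset[0,\infty)$. Since $|J_m|\le C(1+E^{3/2}+(1+E)\sqrt\D)$, we get $\int|J_m(0,t)|\,dt\le C$. Testing \eqref{ent} against $\varphi$ gives the other two bounds of the lemma.

It remains to improve the bound on $v$. Let $f=\int_0^t\sigma$. From $|\sigma|\le C(\theta+\sqrt{\theta\D})$ we get $\|f\|_{L^1(I)}\le C\sqrt\tau$, while $f_x=u-u_0$ is bounded in $L^2(I)$. Hence $|f|\le C\tau^{1/6}$. Also $\int_0^tp\le C\tau^{3/4}$. Thus $\mu|\ln(v/v_0)|=|f+\int_0^tp|\le C\tau^{1/6}$, which suffices for small $\tau$.
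\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem-exist}]
The standard iteration gives a local solution whose lifespan depends only on $\sup_I\|(\ln v_0,u_0,\ln\theta_0)\|_{H^1(I)}$, where $I$ ranges over unit intervals. Linear energy estimates for differences give uniqueness, and show that $U-U^\flat$ stays in $H^1$. It suffices to bound this norm up to a finite maximal time $T^*$.

Let $M_0\ge1$ bound $v^{\pm1},\theta^{\pm1},|u|,\eta_m$ and $\int_0^\infty\langle\D\rangle dt$ for both periodic solutions. Put $M=10M_0$ and $t_0=\max\{0,T^*-\tau(M)\}$. Choose $x_*$ so that $v^{\pm1},\theta^{\pm1},|u|,\eta_m\le2M_0$ for $|x|\ge x_*$ at time $t_0$. For $t_1\in(t_0,T^*)$, the set
\[
\Big\{x\ge x_*:\ \int_{t_0}^{t_1}\big(\D(x,t)+\D(-x,t)\big)dt\le M\Big\}
\]
is nonempty, because $U$ approaches $U_l,U_r$ at infinity. Let $x_0$ be its least element. Apply Lemma~\ref{Lem-half} and its mirror image at $\pm x_0$, and integrate \eqref{ent}. For $t\in[t_0,t_1]$ this gives
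\[
\int_{-x_0}^{x_0}\eta_m(t)+\int_{t_0}^t\!\int_{-x_0}^{x_0}\D\le\int_{-x_*}^{x_*}\eta_m(t_0)+4M_0x_0+2C(M).
\]
At $t=t_1$ the left side is at least $M(x_0-x_*)$. So $x_0$ is bounded independently of $t_1$. The hypothesis of Lemma~\ref{Lem-reg} therefore holds on $[t_0,t_1]$, uniformly in $I$ and $t_1$, and the solution continues past $T^*$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem-P}]
We use the following Sobolev inequality of Ilias \cite{Il}; see also \cite[Theorem 6.8.3]{BGL}. On a closed Riemannian $4$-manifold with $\mathrm{Ric}\ge k>0$ and normalized volume,
\[
\|h\|_{L^4}^2\le\|h\|_{L^2}^2+\frac3{2k}\|\nabla h\|_{L^2}^2 .
\]
Apply it on $\mathbb{CP}^2$ with holomorphic sectional curvature $1$, where $k=\frac32$, to functions of $r=\sin^2(d/2)$, with $d$ the distance from a point. The volume element is $2r\,dr$, and $|\nabla h|^2=r(1-r)h_r^2$. For $h\ge0$ on $(0,1)$ we obtain
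\begin{equation}\label{Sob}
\Big(2\int rh^4\Big)^{1/2}\le t^2+2\mathcal J,\qquad t^2:=2\int rh^2,\quad \mathcal J:=\int r^2(1-r)h_r^2 .
\end{equation}
In the same way, the Poincar\'e and Ladyzhenskaya inequalities on the two-sphere give, with $\bar h=\int h$ and $m=\int h^2$,
\begin{equation}\label{Lad}
\int(h-\bar h)^2\le\tfrac12\I(h),\qquad \int|h|^3\le Cm\big(m+\I(h)\big)^{1/2}.
\end{equation}

\emph{Step 1.} Let $P(h)=\frac23h^3-h^2+\frac13$ and $h\ge0$. By \eqref{Sob} and the Cauchy--Schwarz inequality, $2\int rh^3\le t(t^2+2\mathcal J)$. Hence
\begin{equation}\label{P1}
\int rP(h)\le\frac{P(t)}2+\frac{2t}3\mathcal J=\frac{1+2t}{6(1+t)^2}(t^2-1)^2+\frac{2t}3\mathcal J .
\end{equation}
Moreover $t^2\le2m$ and $t^2-m=2\int r(1-r)hh_r$, so
\begin{equation}\label{P2}
(t^2-m)^2\le(4m-2t^2)\mathcal J .
\end{equation}
Set
\[
\vartheta=\max_{0\le t\le\sqrt2}\Big\{\frac{2t}3+\frac{(2-t^2)(1+2t)}{3(1+t)^2}\Big\}.
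\]
The expression in braces is at most $1-(1-t)^2/3$, and it equals $\frac{11}{12}$ at $t=1$. Thus $\vartheta<1$.

If $m\le1$, then \eqref{P2} and the Cauchy--Schwarz inequality give $(t^2-1)^2\le(4-2t^2)(\mathcal J+\frac{1-m}4)$. By \eqref{P1},
\begin{equation}\label{P3}
\int rP(h)\le\vartheta\mathcal J+\frac{1-m}6 .
\end{equation}
Alternatively, use $(t^2-1)^2\le(1+\epsilon)(t^2-m)^2+C_\epsilon(m-1)^2$. By continuity, for a small fixed $\epsilon$,
\begin{equation}\label{P4}
\int rP(h)\le\frac{1+\vartheta}2\mathcal J+C(m-1)^2\qquad\text{if }m\le1+\epsilon .
\end{equation}

\emph{Step 2.} Let $h=1+\lambda f$, which may change sign. Then $m=1+\lambda y$ with $y=y(f)$, and
\[
\lambda^2\mathcal B(f)=\int\rho\Big[P(|h|)-\frac43h_-^3-g(1-g)h_g^2\Big]dg,\qquad \rho=(1-g)+(1-\lambda)g .
\]
Apply Step 1 to $|h|$, once with $r=1-g$ and once with $r=g$. For $m\ge1+\epsilon$ use instead \eqref{Lad}, Young's inequality and $m\le Cy$. Since $(2-\lambda)/(6\lambda)\le\frac14$, we obtain
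\begin{equation}\label{P5}
\mathcal B(f)+c\Big(\I(f)+\int h_-^3\Big)\le\begin{cases}Cy^2&\text{for all }y,\\ |y|/4&\text{for }y\le0.\end{cases}
\end{equation}

\emph{Step 3.} We show that $\mathcal M(f)\le C\mathcal N$, where $\mathcal N=\I(f)+\int h_-^3+y^2$. Always $\int f^2\le C(1+|y|)$, so $\int f^2\le C\mathcal N$ unless $\mathcal N$ is small. If $\mathcal N$ is small, then $\bar h\ge-\frac12$, and \eqref{Lad} gives
\[
|\bar h-1|\le2|\bar h^2-1|\le C(|y|+\I(f)).
\]
So $\int f^2\le C\mathcal N$ in this case too. Also $(\int f^2)^2\le C(\int f^2+y^2)$, and \eqref{Lad} applied to $f$ gives $\int|f|^3\le C\mathcal N$.

Finally, $y\ge-1/\lambda$, so $y^2\le\frac54|y|$ for $y\le0$. Adding a small multiple of $\mathcal M(f)\le C\mathcal N$ to \eqref{P5} proves the lemma.
\end{proof}

\appendix

\section{Proof of Lemma \ref{Lem-per}}

\begin{proof}
We drop the index $k$ and take norms over one period. Integrating \eqref{ent} over a period gives the hypothesis of Lemma~\ref{Lem-reg}, with $M$ independent of $T$. So the periodic solution is global, and $(\ln v,u,\ln\theta)$ is bounded in $H^1$ uniformly in time. The averages of $U$ are conserved, and hence $\|U-\Ub\|\le C\|U_x\|$.

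The function $h=\mu v_x/v-(u-\bar u)$ satisfies $h_t=p_x$. We use the entropy identity, multiply this equation by $h$, and multiply the equations for $u,\theta$ by $-u_{xx},-\theta_{xx}$. With the uniform bounds we get
\begin{align*}
\frac d{dt}\int\eta(U|\Ub)\,dx+c\|(u,\theta)_x\|^2&\le0,\\
\frac d{dt}\|h\|^2+c\|v_x\|^2&\le C\|(u,\theta)_x\|^2,\\
\frac d{dt}\|(u,\sqrt{c_v}\theta)_x\|^2+c\|(u,\theta)_{xx}\|^2&\le C\|U_x\|^2 .
\end{align*}
A suitable positive combination $\mathcal L$ of the three functionals is equivalent to $\|U-\Ub\|_{H^1}^2$ and satisfies $\mathcal L'+c\mathcal L+c\|(u,\theta)_{xx}\|^2\le0$. The lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGL} D. Bakry, I. Gentil, M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem{EEK} S. Eo, N. Eun, M.-J. Kang, \emph{Stability of a Riemann shock in a physical class: from Brenner--Navier--Stokes--Fourier to Euler}, arXiv:2411.03613.

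\bibitem{Go} J. Goodman, \emph{Nonlinear asymptotic stability of viscous shock profiles for conservation laws}, Arch. Ration. Mech. Anal. 95 (1986).

\bibitem{HKK} S. Han, M.-J. Kang, J. Kim, \emph{Large-time behavior of composite waves of viscous shocks for the barotropic Navier--Stokes equations}, arXiv:2207.05989.

\bibitem{HM} F. Huang, A. Matsumura, \emph{Stability of a composite wave of two viscous shock waves for the full compressible Navier--Stokes equation}, Comm. Math. Phys. 289 (2009).

\bibitem{HY} F. Huang, Q. Yuan, \emph{Stability of large-amplitude viscous shock under periodic perturbation for 1-d isentropic Navier--Stokes equations}, arXiv:2012.13864.

\bibitem{HL} X. Huang, H. Lee, \emph{Time-asymptotic stability of composite wave of viscous shocks and viscous contact wave for Navier--Stokes--Fourier equations}, arXiv:2504.04014.

\bibitem{Il} S. Ilias, \emph{Constantes explicites pour les in\'egalit\'es de Sobolev sur les vari\'et\'es riemanniennes compactes}, Ann. Inst. Fourier 33 (1983).

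\bibitem{Ji} S. Jiang, \emph{Large-time behavior of solutions to the equations of a one-dimensional viscous polytropic ideal gas in unbounded domains}, Comm. Math. Phys. 200 (1999).

\bibitem{KV} M.-J. Kang, A. Vasseur, \emph{Contraction property for large perturbations of shocks of the barotropic Navier--Stokes system}, J. Eur. Math. Soc. 23 (2021).

\bibitem{KVW} M.-J. Kang, A. Vasseur, Y. Wang, \emph{Time-asymptotic stability of generic Riemann solutions for compressible Navier--Stokes--Fourier equations}, arXiv:2306.05604.

\bibitem{KM} S. Kawashima, A. Matsumura, \emph{Asymptotic stability of traveling wave solutions of systems for one-dimensional gas motion}, Comm. Math. Phys. 101 (1985).

\bibitem{KS} A. V. Kazhikhov, V. V. Shelukhin, \emph{Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas}, J. Appl. Math. Mech. 41 (1977).

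\bibitem{KMV} Y.-S. Kwon, J. Meng, A. Vasseur, \emph{$a$-contraction applied to the time-asymptotic stability of weak shocks for a general 1-D viscous system}, arXiv:2611.01258.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'ceva, \emph{Linear and Quasilinear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

\bibitem{LiL} J. Li, Z. Liang, \emph{Some uniform estimates and large-time behavior of solutions to one-dimensional compressible Navier--Stokes system in unbounded domains with large data}, Arch. Ration. Mech. Anal. 220 (2016).

\bibitem{LL} J. Li, Z. Liu, \emph{Stability and optimal decay of viscous contact waves under large perturbations}, arXiv:2611.11528.

\bibitem{LWX} L. Liu, D. Wang, L. Xu, \emph{Asymptotic stability of the combination of a viscous contact wave with two rarefaction waves for 1-D Navier--Stokes equations under periodic perturbations}, arXiv:2205.13161.

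\bibitem{Liu} T.-P. Liu, \emph{Nonlinear stability of shock waves for viscous conservation laws}, Mem. Amer. Math. Soc. 56 (1985).

\bibitem{LZ} T.-P. Liu, Y. Zeng, \emph{Shock waves in conservation laws with physical viscosity}, Mem. Amer. Math. Soc. 234 (2015).

\bibitem{MP} A. Majda, R. L. Pego, \emph{Stable viscosity matrices for systems of conservation laws}, J. Differential Equations 56 (1985).

\bibitem{MN} A. Matsumura, K. Nishihara, \emph{On the stability of travelling wave solutions of a one-dimensional model system for compressible viscous gas}, Japan J. Appl. Math. 2 (1985).

\bibitem{Pe} R. L. Pego, \emph{Stable viscosities and shock profiles for systems of conservation laws}, Trans. Amer. Math. Soc. 282 (1984).

\bibitem{SX} A. Szepessy, Z. Xin, \emph{Nonlinear stability of viscous shock waves}, Arch. Ration. Mech. Anal. 122 (1993).

\bibitem{XYY} Z. Xin, Q. Yuan, Y. Yuan, \emph{Asymptotic stability of shock profiles and rarefaction waves under periodic perturbations for 1-D convex scalar viscous conservation laws}, Indiana Univ. Math. J. 70 (2021).

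\bibitem{YY} Q. Yuan, Y. Yuan, \emph{Periodic perturbations of a composite wave of two viscous shocks for 1-D full compressible Navier--Stokes equations}, arXiv:2012.13934.

\bibitem{ZZ} L. Zhang, H. Zhao, \emph{Stability of viscous shock waves of the compressible Navier--Stokes system with large initial perturbations}, arXiv:2611.29329.

\end{thebibliography}

\end{document}
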